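# The inactive phase of parity-conserving particle systems on ℤ: stability and Pfaffian universality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that annihilating random walks on ℤ are stable under every sufficiently small translation-invariant, finite-range perturbation that conserves parity and leaves the empty state absorbing. This includes branching. The same holds for the domain walls of finite-range voter models. In the perturbed system, finite even populations die out, interfaces are tight, the density is asymptotic to $ct^{-1/2}$, and the rescaled configuration converges to the Pfaffian point process of annihilating Brownian motions. In particular, the one-dimensional Neuhauser–Pacala, affine and rebellious voter models have a noncoexistence phase. The perturbed system need not be monotone or have a dual.

## 1. Introduction

### 1.1 Background

Nearest-neighbour annihilating and coalescing walks on ℤ are Pfaffian point processes [GPTZ], as are their Brownian limits [TZ]. Garrod, Tribe and Zaboronski [GTZ] showed that this survives the addition of pair immigration to annihilation, or of suitable branching to coalescence. These results rest on exact dualities.

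No such solution is available in general for *annihilation with branching*. When offspring are born in pairs, parity is conserved and the particles are the domain walls of a two-type spin system. Cardy and Täuber [CT] predicted that in one dimension weak branching is irrelevant, so that there is an inactive phase governed by pure annihilation. Benitez and Wschebor [BW] later argued that the annihilation fixed point is unstable.

The mathematical literature has concentrated on three spin systems $\xi_t\in\{0,1\}^{\mathbb Z}$. Fix $R\ge2$, and let $f$ be the fraction of the $2R$ sites nearest to $x$ whose type differs from that of $x$. Write $d_x=\mathbf 1\{\xi(x)\ne\xi(x+1)\}$. The flip rate at $x$ is

- $f(1-f+\alpha f)$ in the **Neuhauser–Pacala model**;
- $\alpha f+(1-\alpha)\mathbf 1\{f>0\}$ in the **affine voter model**;
- $\alpha(d_{x-1}+d_x)+(1-\alpha)(d_{x-2}+d_{x+1})$ in the **rebellious voter model**.

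Each is a voter model at $\alpha=1$. To our knowledge, the best previous results are the following.

- The two types coexist for small $\alpha$ in the Neuhauser–Pacala model [NP] and the rebellious model [SS1]. In dimensions $d\ge2$, the former also has coexistence for $\alpha<1$ close to 1 [CP, CMP].
- Interfaces are tight for voter models [CD] and swapping voter models [SS2].
- Extinction, clustering or interface tightness is known for certain other systems with special structure. These include Sudbury's double branching annihilating walk, whose dual interfaces do not branch [Su], threshold voter models [ALM], and models with particular state-dependent rates [BK, BN, N].
- For the three models above, Swart [Sw] showed that a strong form of interface tightness would imply noncoexistence. He records that proving either property, for any of the three and any $\alpha<1$, is open. See also [SS1, Question Q4] and [SV].

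We prove both properties for $\alpha$ near 1, as a consequence of a general stability theorem.

### 1.2 Results

Fix $r\ge1$. A *move* is a map $\phi$ on the subsets of $\{0,\dots,r\}$ such that $\phi(\emptyset)=\emptyset$ and $|\phi(A)|\equiv|A|\pmod 2$. A *model* is a vector $\lambda=(\lambda_\phi)$ of nonnegative rates. For each $x$ and $\phi$, at the times of an independent Poisson process of rate $\lambda_\phi$, the move $\phi$ is applied to the configuration $\eta_t\subset\mathbb Z$ in the window $[x,x+r]$. These clocks couple all initial states. Every translation-invariant, finite-range, parity-conserving system without spontaneous creation has this form.

For finite $\eta$ put $w(\eta)=\max\eta-\min\eta+1$, with $w(\emptyset)=0$. Put $\beta=3$ if $|\eta|$ is odd and $\beta=1$ if $|\eta|$ is even. Let
$$\tau=\inf\{t\ge0:|\eta_t|\le1\},\qquad S=\inf\{t\ge1:|\eta_t|=1\}.$$

**Definition.** A model is *diffusive* if the following hold for some $v\in\mathbb R$ and $K\ge1$.

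**(A)** For all $t\ge1$, all $\eta$ and all intervals $I$ of length $\sqrt t$,
$$E_\eta\int_0^t|\eta_s\cap(I+vs)|\,ds\le Kt.$$

**(B)** For all $t\ge1$, $x\in\mathbb R$ and $\eta,\eta'$ with $\eta\triangle\eta'\subset(-\infty,x]$,
$$P\big(\eta_s\triangle\eta'_s\subset(-\infty,x+vs+K\sqrt t\,]\text{ for all }s\le t\big)\ge\tfrac12,$$
and likewise with $[x,\infty)$ and $[x+vs-K\sqrt t,\infty)$.

**(C)** $P_\eta(\tau>Mw(\eta)^2)\to0$ as $M\to\infty$, uniformly over finite $\eta$.

**(D)** $E_{\{0\}}S<\infty$.

Let $p\ge0$ be finitely supported on $\mathbb Z\setminus\{0\}$ with $p(1)+p(-1)>0$, and let $q\ge0$. The unperturbed models are these.

- **Model I.** Particles jump by $z$ at rate $p(z)$ and annihilate on meeting. Neighbouring sites also swap contents at rate $q$.
- **Model II.** The particles are the walls $\{x:\xi(x)\ne\xi(x+1)\}$ of the voter model in which $x$ copies $x+z$ at rate $p(z)$, and neighbours swap types at rate $q$.

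**Theorem 1 (stability).** For each $r$, the set of diffusive models is open. Models I and II are diffusive.

Let $\Phi(x)=\operatorname{erfc}(x/2)$, and let $\Pi$ be the Pfaffian point process with kernel
$$\frac12\begin{pmatrix}-\Phi''(y-x)&-\Phi'(y-x)\\ \Phi'(y-x)&\operatorname{sgn}(y-x)\,\Phi(|y-x|)\end{pmatrix}.$$
It describes annihilating Brownian motions at time 1 under the maximal entrance law [TZ].

**Theorem 2 (universality).** For every diffusive model there are $\sigma>0$ and $m\in[1,\infty)$ with the following properties.

(a) Started from one particle and viewed modulo translation, the process is positive recurrent. Its stationary mean number of particles is $m$.

(b) For each $\varepsilon\in(0,\frac14]$ there is $K$ such that, for all finite $\eta$ and all $t\ge1$,
$$P_\eta(\tau>t)\le K\big(w(\eta)^2/t\big)^{\beta/2-\varepsilon}.\tag{E}$$

(c) $\sup_\eta P_\eta(0\in\eta_t)\to0$. Moreover $E_\eta|\eta_t\cap[x,x+\sqrt t]|$ is bounded uniformly in $\eta$, $x$ and $t$.

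(d) If $\eta_0$ is i.i.d. Bernoulli$(\varrho)$ with $0<\varrho<1$, then as $t\to\infty$
$$\frac{\eta_t-vt}{\sigma\sqrt t}\Longrightarrow\Pi,\qquad P(0\in\eta_t)\sim\frac{m}{2\sigma\sqrt{\pi t}}.$$
The first convergence is that of random closed sets in the Fell topology.

**Corollary 3.**

(a) Theorem 2 applies to Model I with any translation-invariant, finite-range, parity-conserving branching added at a sufficiently small rate. This includes exclusion walks whose neighbouring particles annihilate at any rate $a\in(0,2]$: take $p(\pm1)=a/2$ and $q=1-a/2$.

(b) Consider translation-invariant spin systems of a fixed finite range that are symmetric in the two types and have both constant states absorbing. If the flip rates are close enough to those of a voter model with kernel $p$ as above, then Theorem 2 applies to the walls. In particular, finite sets of either type die out, and every invariant law is a mixture of the two constant states.

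(c) This holds for the Neuhauser–Pacala, affine and rebellious voter models for all $\alpha$ sufficiently close to 1.

Together with [NP, SS1], this proves that the one-dimensional Neuhauser–Pacala and rebellious models each have two nontrivial phases. Our neighbourhoods are not explicit, and we do not prove uniqueness of the critical point.

### 1.3 Method

Three walkers avoid each other for time $t$ with probability of order $t^{-3/2}$, which is integrable. This is the usual heuristic for the irrelevance of branching [CT, SV]. The difficulty is that the offspring branch in turn, and no comparison principle controls the resulting clouds.

We use a compactness bootstrap, in the spirit of Avellaneda and Lin [AL]. If (A), (B) and (E) hold up to time $T$ with *some* constant, then every scaling limit at those scales consists of annihilating Brownian motions (§§3–4). Brownian estimates then give the same bounds up to time $2T$, with a constant that does not depend on the assumed one (§5). So there is no first scale at which the bounds fail. Conditions (A) and (B) are chosen because the Markov property upgrades them to tail bounds, which control rare dense clouds.

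## 2. Preliminaries

The constants $C,c>0$ may change from line to line, and UI means uniformly integrable. We use two elementary facts.

*Finite speed.* Uniformly for bounded $\lambda$, a time-ordered chain of overlapping moves leads from a given site to distance $d$ within time $t$ with probability at most $Ce^{Ct-d}$. Hence, if $\lambda_n\to\lambda$, the law of the trajectory from a fixed finite state converges in total variation on bounded time intervals.

*Separation.* Sets at distance greater than $r$ from each other meet different windows. So a union of such sets evolves as a union of independent processes, until two of them first come within distance $r$.

**Lemma 4.** Suppose (A) and (B) hold for $1\le t\le T$, and fix $M\ge1$. The following hold for $1\le t\le MT$, with constants depending only on $K,r,M$.

(a) For every $a>0$, (B) holds with $a$ in place of $K$ and $1-Ce^{-ca}$ in place of $\frac12$.

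(b) If $|I|\ge\sqrt t$, then $O=\int_0^t|\eta_s\cap(I+vs)|\,ds$ satisfies $(E_\eta O^2)^{1/2}\le C|I|\sqrt t$.

*Proof.* First let $t\le T$. When the rightmost discrepancy first passes $x+vs+K\sqrt t$, it overshoots by at most $r$. Since (B) holds for all pairs of states, the strong Markov property gives
$$P\big(\text{a discrepancy passes }x+vs+j(K\sqrt t+r)\text{ at some }s\le t\big)\le2^{-j}.\tag{1}$$
This proves (a). Covering $I$ gives $EO\le2K|I|\sqrt t$. The Markov property gives $EO^2\le2(\sup EO)^2$, where the supremum is over initial states and translates of $I$. This proves (b). For $t\le MT$, concatenate at most $\lceil M\rceil$ time intervals. ∎

Part (a) has two uses, each with error probability $Ce^{-ca}$ up to time $t$, in the frame moving at velocity $v$.

- *Confinement.* A finite configuration stays within $a\sqrt t$ of its initial convex hull. To see this, compare with $\emptyset$.
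- *Cutoff.* Two configurations that agree on an interval continue to agree on that interval shortened by $a\sqrt t$ at each end. To see this, change the two sides one at a time.

**Lemma 5.** Let $\lambda$ be diffusive with velocity $v$. There is $K_1=K_1(\lambda)$ with the following property. If $\lambda_n\to\lambda$, $u_n\to v$ and $T<\infty$, then for large $n$ the model $\lambda_n$ satisfies (A) and (B) for $1\le t\le T$, with velocity $u_n$ and constant $K_1$.

*Proof.* By Lemma 4, after enlarging $K$, the model $\lambda$ satisfies (B) with probability $\frac34$ and satisfies (A) for intervals of length $3\sqrt t$. For large $n$ the two frames differ by at most 1 up to time $T$. Couple the clocks to agree in a large fixed space-time box with probability tending to 1. By finite speed, the error from outside the box is arbitrarily small, uniformly in the initial states. ∎

### Brownian facts

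Take coalescing Brownian motions of variance $\sigma^2>0$ started from all rationals, and let $\mathcal C_t$ be their set of positions at time $t$. The starting points leading to a given point of $\mathcal C_t$ span an interval of positive length, called its *basin*. Annihilating Brownian motions (ABM) $Z$ from a finite set can be built from an independent such flow: $Z_t$ consists of the points of $\mathcal C_t$ whose basins contain an odd number of points of $Z_0$.

By [TZ, Theorem 2], $\mathcal C_t/(\sigma\sqrt t)$ is Pfaffian with twice the kernel of $\Pi$. This gives the following.

**(W1)** $\mathcal C_t$ is stationary, with intensity $1/(\sigma\sqrt{\pi t})$ and two-point intensity at most $C/t$. Its independent $\frac12$-thinning has the law of $\sigma\sqrt t\,\Pi$. It is mixing, and by [TZ, §2.3] each bounded interval is empty with positive probability. So it almost surely has arbitrarily long gaps in $(0,\infty)$.

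**(W2)** If $Z_0$ lies in an interval of length $a$, then $P(|Z_t|\ge2)\le C(a/\sqrt t)^\beta$, where $\beta$ is given by the parity of $|Z_0|$.

To prove (W2) in the even case, note that the paths from the two endpoints must not have met. In the odd case, the monotone flow map must take at least three values on the dyadic points of the interval. Then some dyadic subinterval has three distinct images at its endpoints and midpoint, since otherwise, by induction, only two values occur. By the Karlin–McGregor formula, three Brownian motions at spacing $b$ avoid each other up to time $t$ with probability at most $C(b/\sqrt t)^3$. Finally $\sum_k2^k(a2^{-k})^3\le Ca^3$.

## 3. One cluster

Fix a diffusive model $\lambda$ with velocity $v$. Write $P^n$ for probabilities under $\lambda_n$. Call a sequence $(\lambda_n,v_n,T_n)$, with $1\le T_n<\infty$, *admissible* if $\lambda_n\to\lambda$, $T_n\to\infty$, and:

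1. (A) and (B) hold for $\lambda_n$ and $1\le t\le T_n$, with velocity $v_n$ and a constant independent of $n$;
2. $\sup\{P^n_\eta(\tau>t): n,\ \eta,\ Mw(\eta)^2\le t\le T_n\}\to0$ as $M\to\infty$;
3. the laws of $S\wedge T_n$ under $P^n_{\{0\}}$ are UI.

The *constant sequence* $(\lambda,v,T_n)$ is admissible for any $T_n\to\infty$. In §§3–4 we fix an admissible sequence, and $C,c$ may depend on it.

Start $\lambda_n$ from $\{0\}$, and let $X$ be the position of the particle at time $S$. Define
$$S_n=S\wedge T_n,\qquad \Delta_n=(X-v_nS)\mathbf 1\{S\le T_n\},$$
$$W_n=\sup_{s\le S_n}\max_{x\in\eta_s}|x-v_ns|,\qquad H_n=\int_0^{S_n}|\eta_s|\,ds.$$
Note that $|\Delta_n|\le W_n$.

**Lemma 6.** The sequences $W_n^2$ and $H_n$ are UI.

*Proof.* We use a good-λ inequality. Suppose each $U_n\ge0$ is integrable, $(V_n)$ is UI, and for some $\delta,u_0>0$
$$P(U_n>9u)\le P(V_n>\delta u)+\tfrac1{18}P(U_n>u)\qquad(u\ge u_0).\tag{2}$$
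Put $g_n(u)=E(U_n-u)^+$. Integrating (2) gives
$$g_n(9u)\le9\delta^{-1}E(V_n-\delta u)^++\tfrac12g_n(u).$$
Since $g_n(u)\le8u+g_n(9u)$, we get $\sup_ng_n(u_0)<\infty$. Thus $\lim_{u\to\infty}\sup_ng_n(u)$ is finite and at most half of itself. So $(U_n)$ is UI.

Take $U_n=W_n^2$ and $V_n=S_n$. Confinement shows that $U_n$ is integrable. Let $R$ be the first time a particle leaves $v_ns+[-\sqrt u,\sqrt u]$. Then $\{R<S_n\}\subset\{U_n>u\}$. For $u\ge r^2$, all particles at time $R$ are within $2\sqrt u$ of $v_nR$. On $\{U_n>9u,\ V_n\le\delta u\}$ we therefore have $R<S_n$, and the configuration then spreads a further $\sqrt u$ within time $\delta u\wedge T_n$. For $u\ge1/\delta$ this has conditional probability at most $Ce^{-c/\sqrt\delta}$. Taking $\delta$ small gives (2).

Next take $U_n=H_n\le T_n(2W_n+1)$ and $V_n=S_n+W_n^2$. Let $R$ be the time at which $\int_0^R|\eta_s|ds=u$, so that $\{R<S_n\}=\{U_n>u\}$. On $\{U_n>9u,\ V_n\le\delta u\}$, the interval $v_ns+[-\sqrt{\delta u},\sqrt{\delta u}]$ accumulates occupation time $8u$ within time $\delta u\wedge T_n$ after $R$. By Lemma 4(b) this has conditional probability at most $C\delta$. Again (2) follows. ∎

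Define the corrected velocity $\hat v_n=v_n+E\Delta_n/ES_n$. Given $L_n\to\infty$ with $L_n^2=O(T_n)$, put
$$Y^n_s=L_n^{-1}\big(\eta_{L_n^2s}-\hat v_nL_n^2s\big).$$
A *cluster at $y$* is a sequence of nonempty finite rescaled configurations, of fixed parity, whose extreme points both tend to $y$. Its cardinality need not be bounded. Throughout, $B$ is a standard Brownian motion.

**Lemma 7.** We have $\hat v_n-v_n=O(T_n^{-1/2})$ and $\hat v_n\to v$. There are $\sigma>0$ and $m\in[1,\infty)$, depending only on $\lambda$, such that the following holds whenever $Y^n_0$ is a cluster at $y$.

(a) If the cluster is even, then its lifetime, its maximal distance from $y$, and $\int_0^\infty|Y^n_s|ds$ all tend to 0 in probability.

(b) If it is odd, then, locally uniformly in $s$,
$$\Big(\min Y^n_s,\ \max Y^n_s,\ \int_0^s|Y^n_u|du\Big)\Longrightarrow(y+\sigma B_s,\ y+\sigma B_s,\ ms).$$

*Proof.* **Cycles.** Start from one particle and iterate the stopping time $S$. By translation invariance this gives i.i.d. cycles, each of length at least 1. Condition 3 gives $P^n(S>T_n)=o(1/T_n)$. So, with probability tending to 1, the first $O(T_n)$ cycles are untruncated and agree with i.i.d. copies of $(S_n,\Delta_n,W_n,H_n)$.

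**The velocity.** Take $k=\lfloor cT_n\rfloor$, where $c\sup_nES_n\le\frac14$. With probability at least $\frac34-o(1)$, the first $k$ cycles end by time $T_n$. The sum of their displacements $\Delta_n$ is then the position of a particle in the moving frame before time $T_n$. By confinement, this sum is at most $C\sqrt{T_n}$ in absolute value, outside an event of probability $\frac14$. By Lemma 6 and Chebyshev's inequality, it is within $C\sqrt k$ of $kE\Delta_n$, outside another event of probability $\frac14$. Hence $E\Delta_n=O(T_n^{-1/2})$.

It follows that the two frames differ by $O(\sqrt t)$ at times $t=O(T_n)$. So Lemma 4 also holds with velocity $\hat v_n$.

The $v_n$ are bounded. This follows from confinement at $t=1$, since a lone particle stays still for a unit of time with probability bounded below. Therefore $\Delta_n+v_nS_n$ is UI. By finite speed, $(S_n,\Delta_n+v_nS_n,H_n)$ converges in law to the triple $(S,X,H)$ under $\lambda$, where $H=\int_0^S|\eta_s|ds$. So $\hat v_n\to EX/ES$. Applying this to the constant sequence shows that $EX/ES=v$.

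**A single particle.** The variable $\hat\Delta_n=\Delta_n-(\hat v_n-v_n)S_n$ is centred and converges in law to $X-vS$. Since $S_n\le T_n$, we have $\hat\Delta_n^2\le2W_n^2+CS_n$, which is UI. Put
$$\sigma^2=\frac{E(X-vS)^2}{ES},\qquad m=\frac{EH}{ES}.$$
Donsker's theorem for triangular arrays applies to the $\hat\Delta_n$, and the weak law of large numbers applies to the $S_n$ and $H_n$. By uniform integrability, the maxima of $S_n$, $W_n^2$ and $H_n$ over $O(L_n^2)$ cycles are $o(L_n^2)$ in probability. Within a cycle, all particles stay within $W_n+C\sqrt{S_n}$ of the starting point in the corrected frame. This proves (b) for one particle.

If $\sigma$ were 0, separation would show that under $\lambda$ two particles at distance $L$ stay apart for time $ML^2$ with probability tending to 1, for every $M$. This contradicts (C).

**A general cluster.** Condition 2 gives $\tau/L_n^2\to0$ in probability. By Lemma 4, in rescaled time $[0,\delta]$ both the displacement and the occupation time are $O(\sqrt\delta)$ in probability. Let $\delta\to0$ and apply the strong Markov property at $\tau$. ∎

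## 4. The Brownian limit

We record a trajectory $Y$ of finite subsets of ℝ by three objects:

- its closed graph $\Gamma(Y)$, in the Fell topology of $[-\infty,\infty]\times[0,\infty)$;
- its occupation measure $\mu(Y)=\int\sum_{y\in Y_s}\delta_{(y,s)}\,ds$, in the vague topology;
- its spin path $\chi(Y):s\mapsto(-1)^{|Y_s\cap(-\infty,\,\cdot\,]|}\in L^1_{\rm loc}(\mathbb R)$, in the Skorokhod topology.

The spin path of an ABM is continuous, including at annihilations.

**Proposition 8.** Suppose $Y^n_0$ is a union of $k$ clusters at distinct points $y_1,\dots,y_k$. Let $Z$ be an ABM of variance $\sigma^2$ started from the locations of the odd clusters. Then
$$\big(\Gamma(Y^n),\mu(Y^n),\chi(Y^n)\big)\Longrightarrow\big(\Gamma(Z)\cup\{(y_i,0)\}_{i\le k},\ m\mu(Z),\ \chi(Z)\big).$$

*Proof.* We use induction on $k$. Run the clusters independently until the first time $R_n$ at which two of them are within distance $r/L_n$. By separation, this gives the correct law up to time $R_n$. By Skorokhod representation, we may assume the convergences in Lemma 7 hold almost surely. The even clusters vanish before meeting any other cluster. If at most one cluster is odd, the claim follows.

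Otherwise let $R$ be the first meeting time of the limiting Brownian motions. Almost surely exactly one pair meets at $R$, and those two paths cross immediately afterwards. Clusters cannot exchange order without first coming within distance $r/L_n$. Hence $R_n\to R$, and all three objects converge up to that time.

At time $R_n$ the state is a union of at most $k-1$ clusters at distinct points, with the colliding pair forming one even cluster. Apply the strong Markov property and the induction hypothesis, and concatenate. The additional graph point is the collision point, which already belongs to $\Gamma(Z)$. ∎

A fixed time is almost surely not a collision time. So under a Skorokhod coupling:

**(★)** If $u_n\to s>0$ are deterministic times, then $Y^n_{u_n}$ eventually consists of exactly one odd cluster at each point of $Z_s$.

**Corollary 9.** Let $Y^n_0\subset[-A,A]$ be arbitrary, possibly random, and let $\delta>0$. Every subsequence has a further subsequence, and deterministic times $s_n\to s_*\in[0,\delta]$, such that $Y^n_{s_n+\,\cdot}$ converges in the sense of Proposition 8. The limit is an ABM $(Z_s)_{s\ge s_*}$ with a random finite initial state.

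*Proof.* Lemma 4(b) bounds $E\int_0^\delta\sum_{y\in Y^n_s}e^{-|y|}ds$ uniformly in $n$. Choose $s_n\le\delta$ so that $E\sum_{y\in Y^n_{s_n}}e^{-|y|}$ is bounded. Together with confinement, this makes both the number and the positions of the points of $Y^n_{s_n}$ tight. Pass to an almost surely convergent representation along a subsequence. Group the points with equal limits into clusters, and apply Proposition 8 conditionally. ∎

Translating $Y^n$ by an $n$-dependent real amount does not affect these results, because such a shift differs from a lattice translation by $O(1/L_n)$.

The bounds in the next lemma depend on $\lambda$, but **not on the admissible sequence**. They hold for every sequence of initial states, and hence uniformly over initial states.

**Lemma 10.**

(a) $\limsup_nE\int_0^1|Y^n_s\cap[0,1]|\,ds\le2m/(\sigma\sqrt\pi)$.

(b) For $s>0$, every subsequential Fell limit in law of $Y^n_s$ can be coupled to be a subset of $\mathcal C_{s/2}$.

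(c) If $Y^n_0\subset(-\infty,0]$ and $b>0$, then
$$\limsup_nP\big(Y^n_s\cap[b+1,\infty)\ne\emptyset\text{ for some }s\le1\big)\le P\big(\sigma\max_{s\le1}B_s\ge b\big).$$
The mirror statement also holds.

(d) There is $C_0=C_0(\sigma)$ such that, if the initial states have fixed parity and $\limsup_n w(\eta_0)/L_n\le a$ for some $a>0$, then $\limsup_nP^n(\tau>L_n^2/2)\le C_0a^\beta$.

*Proof.* Work along an arbitrary subsequence. For (a)–(c), delete the initial particles outside $[-A,A]$. By Lemma 4(a), this affects the region in question with probability at most $Ce^{-cA}$. (For (b), use the region $[-A/2,A/2]$.) Apply Corollary 9, and at the end let $\delta\to0$ and $A\to\infty$.

(a) The integral is bounded in $L^2$ by Lemma 4(b). So the cutoff error vanishes, and we may pass expectations to the limit. The times in $[0,\delta]$ contribute at most $C\sqrt\delta$. By (W1), the remaining times contribute at most $m\int_\delta^1(\sigma\sqrt{\pi(s-\delta)})^{-1}ds$.

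(b) Take $\delta<s/2$, and build $Z$ after time $s/2$ from a coalescing flow. Then $Z_s\subset\mathcal C_{s/2}$. The Fell space is compact and inclusion is a closed relation, so the coupling persists as $A\to\infty$.

(c) Except with probability $Ce^{-c/\sqrt\delta}$, we have $Y^n_s\subset(-\infty,1]$ for all $s\le\delta$. In that case $Z$ stays to the left of the flow line from $(1,s_*)$.

(d) Except with probability $Ce^{-ca/\sqrt\delta}$, the set $Z_{s_*}$ lies in an interval of length $3a$. It has the same parity as $\eta_0$. Take $\delta\le\frac18$. By (W2), $|Z_{1/4}|\le1$ except with a further probability $C_0a^\beta$. In that case $Y^n_{1/4}$ has width $o(1)$, by (★). Condition 2 then gives $\tau\le L_n^2/2$ with conditional probability tending to 1. Let $\delta\to0$. ∎

## 5. The bootstrap

**Proposition 11.** Fix $\varepsilon\in(0,\frac14]$. There is $K_*=K_*(\lambda,\varepsilon)$ with the following property. For every admissible sequence and all large $n$, the model $\lambda_n$ satisfies (A), (B) and (E) for $1\le t\le2T_n$, with velocity $\hat v_n$ and constant $K_*$.

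*Proof.* For (A) and (B), it suffices to exclude failure along a subsequence of times $t_n\le2T_n$. Lemma 5 handles bounded $t_n$. So assume $t_n\to\infty$, and take $L_n=\sqrt{t_n}$.

**Bound (A).** This is Lemma 10(a).

**Bound (B).** Let $b_n(t)$ be the infimum of the constants for which $\lambda_n$ satisfies (B) at time $t$ with velocity $\hat v_n$. Put
$$\kappa=\lim_{N\to\infty}\sup\{b_n(t):n\ge N,\ N\le t\le2T_n\}.$$
By Lemma 4, $\kappa<\infty$. We must bound $\kappa$ in terms of $\lambda$ alone. Take a subsequence along which $t_n\to\infty$ and $b_n(t_n)\to\kappa$.

Choose $b$ with $P(\sigma\max_{s\le1}B_s\ge b)\le\frac1{32}$. By (W1), choose $G$ so that, with probability at least $\frac{15}{16}$, the set $\mathcal C_{1/200}$ misses some closed subinterval of $(0,G)$ of length $2b+4$. Both $b$ and $G$ depend only on $\sigma$.

Consider two rescaled processes that initially agree on $(0,\infty)$. Apply (1) at time $t_n/100$, with constant $\kappa+1$ and $j=4$. For large $n$, with probability at least $\frac{15}{16}$, the processes agree to the right of $y_0=(\kappa+1)/2$ up to rescaled time $\frac1{100}$.

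At that time, by Lemma 10(b), the first process has a gap of length $2b+4$ inside $(y_0,y_0+G)$, with probability at least $\frac{15}{16}-o(1)$. If both events occur, the gap is common to the two processes.

In each process, apply Lemma 10(c) to the part on each side of the gap, and use separation. With conditional probability at least $1-\frac4{32}-o(1)$, the middle interval of length 2 stays empty in both processes until time 1. A discrepancy cannot cross this interval, because each move has range $r$.

The total failure probability is at most $\frac14+o(1)$, uniformly in the initial states. The mirror argument is identical. Hence $\kappa\le(\kappa+1)/2+G$, that is, $\kappa\le2G+1$.

**Bound (E).** We first claim that for each $M\ge2$ there is $t_*=t_*(\lambda,M)\ge1$ such that, for large $n$,
$$P^n_\eta(\tau>t/2)\le3C_0\Big(\frac1{\sqrt M}\vee\frac{w(\eta)}{\sqrt t}\Big)^\beta\quad\text{whenever }t_*\vee w(\eta)^2\le t\le2T_n.\tag{3}$$
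Lemma 10(d), applied to constant sequences, provides $t_*$ such that $\lambda$ itself satisfies this bound with $2C_0$ for all $t\ge t_*\vee w(\eta)^2$. Suppose (3) fails along a subsequence of times $t_n$. If $t_n\to\infty$, this contradicts Lemma 10(d). If $t_n$ is bounded, only finitely many shapes $\eta$ are involved, and it contradicts convergence in total variation. This proves (3).

From here on, constants depend only on $\lambda$ and $\varepsilon$, because we apply Lemma 4(a) with the improved bound (B).

Given $\eta$ and $t$ as in (3), let $J$ be the largest integer with $tM^{-J}\ge t_*\vee w(\eta)^2$. For $0\le j\le J$ put
$$s_j=tM^{j-J},\qquad u_j=1\vee\frac{w(\eta_{s_j})}{\sqrt{s_j}},\qquad U_j=u_j^3\,\mathbf 1\{\tau>s_j\}.$$
By confinement, $EU_0\le C$ and
$$u_{j+1}\le1+u_j/\sqrt M+\Xi_j,$$
where $\Xi_j\ge0$ has a conditional exponential tail given $\mathcal F_{s_j}$, uniformly in $M$.

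If $u_j\ge\sqrt M$, this gives $E[U_{j+1}\mid\mathcal F_{s_j}]\le CM^{-3/2}U_j$.

If $u_j<\sqrt M$, all conditional moments of $u_{j+1}$ are bounded. Since $s_{j+1}-s_j\ge s_{j+1}/2$, (3) and Hölder's inequality give
$$E[U_{j+1}\mid\mathcal F_{s_j}]\le C(u_j/\sqrt M)^{\beta-\varepsilon}\,\mathbf 1\{\tau>s_j\}.$$

In both cases $E[U_{j+1}\mid\mathcal F_{s_j}]\le CM^{-(\beta-\varepsilon)/2}U_j$, with $C$ independent of $M$. Fix $M$ so that $C\le M^{\varepsilon/2}$, and put $\gamma=\beta/2-\varepsilon$. Then
$$P^n_\eta(\tau>t)\le EU_J\le CM^{-J\gamma}\le C\big(Mt_*w(\eta)^2/t\big)^\gamma.$$
For $t<t_*\vee w(\eta)^2$, (E) is trivial after enlarging the constant. ∎

**Proof of openness in Theorem 1.** Take $\varepsilon=\frac14$. Proposition 11 for constant sequences shows that $\lambda$ satisfies (E) with constant $K_*$ for all $t$. Put $K=\max(K_*+1,K_1)$. Say that a model is *good up to $T$* if, for some velocity, it satisfies (A), (B) and (E) with constant $K$ for $1\le t\le T$.

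For fixed $T$, every model close enough to $\lambda$ is good up to $T$. For (A) and (B) this is Lemma 5. For (E), only the finitely many shapes with $w(\eta)^2\le T$ matter, and convergence in total variation applies.

Suppose that $\lambda_n\to\lambda$ and that each $\lambda_n$ fails to be good up to some finite time. Let $T_n$ be the largest power of 2 up to which $\lambda_n$ is good. Then $T_n\to\infty$. The sequence is admissible. Indeed, (E) gives condition 2, and condition 3 follows from
$$P^n_{\{0\}}(S>t)\le K(t-1)^{-5/4}\,E^n_{\{0\}}w(\eta_1)^{5/2}\le Ct^{-5/4}\qquad(2\le t\le T_n).\tag{4}$$
By Proposition 11, $\lambda_n$ is good up to $2T_n$ for large $n$. This is a contradiction.

So every model near $\lambda$ is good up to every $T$. Its velocities $v_T$ are bounded, as in Lemma 7. Any limit point of $v_T$ as $T\to\infty$ gives (A) and (B) for all $t$, with constant $3K$. Finally (E) gives (C), and (4) gives (D). ∎

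## 6. Proof of Theorem 2

Given $L_n\to\infty$, use the constant sequence with $T_n=L_n^4$. Then $\hat v_n-v=O(L_n^{-2})$, so we may replace $\hat v_n$ by $v$ in the definition of $Y^n$.

### Parts (a), (b) and the first claim of (c)

By (D), the chain modulo translations is positive recurrent on the class of the singleton. Let $\pi$ be its stationary law. The renewal-reward theorem identifies the mean size under $\pi$ as $EH/ES=m$. This proves (a).

By stationarity of $\pi$, the law at any time of the chain started from the singleton is at most $\pi/\pi(\text{singleton})$. Therefore
$$(|\eta_s|)_{s\ge0}\text{ is UI under }P_{\{0\}},\qquad E_{\{0\}}|\eta_s|\to m.\tag{5}$$

Part (b) is Proposition 11. The first claim of (c) follows from Lemma 10(b), since $P(0\in\mathcal C_{1/2})=0$.

### The Pfaffian limit

Cut off the rescaled Bernoulli state outside $[-A,A]$. Fix $\delta\le\frac12$ and apply Corollary 9 with $\delta/2$, so that (★) holds at times $\delta$ and 1.

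Let $y_0<\dots<y_k$ lie in $(-A,A)$, with smallest spacing $g$. Put $e_i=(-1)^{|Z_\delta\cap(y_{i-1},y_i]|}$. We claim that for every nonempty $Q\subset\{1,\dots,k\}$,
$$\Big|E\prod_{i\in Q}e_i\Big|\le Ce^{-cg/\sqrt\delta}.\tag{6}$$

Choose $i\in Q$ and a block of $\lfloor\sqrt{L_n}\rfloor$ sites in the middle of the $i$th interval. The parity of this block has bias at most $|1-2\varrho|^{\lfloor\sqrt{L_n}\rfloor}$, which tends to 0. So we can couple two copies of the initial state that agree outside the block and, with probability $1-o(1)$, have opposite parities inside it.

The symmetric difference of the two copies then stays odd. By Lemma 4(a), it stays inside the $i$th interval until time $\delta$, except with probability $Ce^{-cg/\sqrt\delta}$. When it does, the two products of parities have opposite signs. They have the same law, so (6) follows on letting $n\to\infty$.

By Fourier inversion, $(e_1,\dots,e_k)$ is within $C2^ke^{-cg/\sqrt\delta}$ of uniform in total variation.

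Now build $Z$ after time $\delta$ from an independent coalescing flow. Fix a compact interval $I$, and let $y_0<\dots<y_k$ be the endpoints of the basins of the points of $\mathcal C_{1-\delta}\cap I$. The $i$th of these points belongs to $Z_1$ exactly when $e_i=-1$. By Brownian scaling, $k$, $1/g$, $y_0$ and $y_k$ are tight, uniformly in $\delta\le\frac12$.

Thus the total variation distance between $Z_1\cap I$ and the $\frac12$-thinning of $\mathcal C_{1-\delta}\cap I$ tends to 0 as $\delta\to0$ and $A\to\infty$. So does the cutoff error. By (W1), every subsequential limit of $Y^n_1$ is $\sigma\Pi$.

### The density

It remains to control the number of particles at a fixed time. Put
$$f(t)=1\vee\sup\big\{E_\eta|\eta_s\cap I|:\ 1\le s\le t,\ \eta\subset\mathbb Z,\ |I|=\sqrt s\big\}<\infty.$$

**Lemma 12.** Let $h,a\ge1$ and let $J$ be an interval of length $\sqrt h$. If $\eta$ and $\eta'$ agree within distance $a\sqrt h$ of $J-vh$, then
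$$E|(\eta_h\triangle\eta'_h)\cap J|\le Ce^{-ca}f(h).$$

*Proof.* Let $k=\lfloor\log_2h\rfloor$. Put $h_j=2^{-j}h$ and $a_j=a2^{-j/4}$ for $j\le k$, and $h_{k+1}=a_{k+1}=0$. Let $D_j$ be the event that, at time $h-h_j$, the processes agree within distance $a_j\sqrt h$ of $J-vh_j$.

The event $D_0$ holds, and on $D_{k+1}$ there is no discrepancy in $J$. Since $(a_j-a_{j+1})\sqrt h\ge ca2^{j/4}\sqrt{h_j}$, cutoff gives
$$P(D_j\setminus D_{j+1})\le C\exp(-ca2^{j/4}).$$
Given the past at time $h-h_{j+1}$, each process has expected count at most $C2^{j/2}f(h)$ in $J$ at time $h$. For $j<k$, cover $J$ by intervals of length $\sqrt{h_{j+1}}$. For $j=k$, count the sites of $J$. Summing over $j$ proves the lemma. ∎

Fix $\theta\le\frac12$ with $1/\theta\in\mathbb N$, and put $h=\theta^2t$ and $a=\theta^{-1/4}$. For an interval $J$ of length $\sqrt h$, let $J^+$ be the closed $a\sqrt h$-neighbourhood of $J-vh$. Its length is at most $3\theta^{3/4}\sqrt t$. Define
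$$\zeta=\eta_{t-h}\cap J^+,\qquad F(\zeta)=E_\zeta|\eta_h\cap J|\le f(t).$$
By Lemma 12,
$$\big|E|\eta_t\cap J|-EF(\zeta)\big|\le C\theta^{3/2}f(t).\tag{7}$$
Here and below, $C$ does not depend on $\theta$.

**Boundedness of $f$.** By (C), choose $\delta>0$ so that $w(\zeta)<\delta\sqrt t$ implies $P_\zeta(\tau>h/2)\le\theta^{3/2}$. For such $\zeta$, apply the Markov property at $\tau\wedge(h/2)$ and use (5). This gives $F(\zeta)\le C+C\theta^{3/2}f(t)$.

By Lemma 10(b) and (W1), $P(w(\zeta)\ge\delta\sqrt t)\le C\theta^{3/2}$ for large $t$, uniformly in $\eta_0$ and $J$. Summing (7) over $1/\theta$ adjacent intervals, we obtain, for large $t$,
$$\sup_{\eta,x}E_\eta|\eta_t\cap[x,x+\sqrt t]|\le C/\theta+C\theta^{1/2}f(t).$$
Choose $\theta$ with $C\theta^{1/2}\le\frac12$. Since $f$ is finite and nondecreasing, it is bounded. This completes (c).

**The constant.** Take $J=vt+[0,\theta\sqrt t]$. We claim that if $(\zeta-v(t-h))/\sqrt t$ is an odd cluster at $y$, then
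$$F(\zeta)\to m\,P(y+\sigma\theta B_1\in[0,\theta]).\tag{8}$$

By (C), we can choose times $h'=o(h)$ with $P_\zeta(\tau>h')\to0$. Since $f$ is bounded, the event $\{\tau>h'\}$ contributes $o(1)$ to $F(\zeta)$. By confinement, we may therefore start from a single particle.

Let $R$ be the first time after $h-\sqrt h$ at which there is exactly one particle, and let $X_R$ be its position. By (a), $R\le h-\sqrt h/2$ with probability tending to 1. By Lemma 7 and (5), replacing $|\eta_h\cap J|$ with
$$|\eta_h|\,\mathbf 1\{R\le h-\sqrt h/2,\ X_R+v(h-R)\in J\}$$
changes its expectation by $o(1)$. Conditioning at time $R$, and using (5) and Lemma 7 again, gives (8).

Now take the Bernoulli initial state. The rescaled $\zeta$ converges in law to the restriction of $\Pi'=\sigma\sqrt{1-\theta^2}\,\Pi$ to $[-a\theta,(1+a)\theta]$. By (★) and cutoff, each limit point comes from an odd cluster. The second factorial moment of the number of limit points is $O(\theta^{3/2})$. So (7), (8), the boundedness of $F$ and a Gaussian tail bound give
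$$E|\eta_t\cap J|=m\,E\sum_{y\in\Pi'}P(y+\sigma\theta B_1\in[0,\theta])+O(\theta^{3/2})+o(1).$$
The main term equals $m\theta/(2\sigma\sqrt{\pi(1-\theta^2)})$. By translation invariance, the left side equals $(\theta\sqrt t+O(1))P(0\in\eta_t)$. Divide by $\theta$, let $t\to\infty$, and then let $\theta\to0$. This completes (d). ∎

## 7. The unperturbed models

Place arrows from $x$ to $x+z$ at rate $p(z)$, and swap marks on each edge at rate $q$. A *line* follows every arrow out of its current site and crosses every adjacent swap mark. Lines are finite-range random walks with drift $\bar v=\sum_zzp(z)$, and they coalesce on meeting.

In Model I, $\eta_t$ is the set of sites reached by an odd number of lines from $\eta_0$. In Model II, the lines run backwards in time and trace the origin of each spin.

**Lemma 13.**

(a) Lines from neighbouring sites are still distinct after time $t$ with probability at most $C/\sqrt t$.

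(b) A given site is reached at time $t$ by some line from time 0 with probability at most $C/\sqrt t$.

(c) The probability that some line crosses the strip $\{(y,s):0\le y-x-\bar vs\le a\sqrt t\}$ during $[0,t]$ tends to 0 as $a\to\infty$, uniformly in $x$ and $t\ge1$. Here lines may start at any time in $[0,t]$.

*Proof.* (a) The distance between the lines evolves as the absolute value of the symmetric irreducible walk with rates $p(z)+p(-z)+2q\mathbf 1\{|z|=1\}$, with one exception: a jump to 0 caused by a swap leaves the distance at 1. The hitting time $R$ of 0 from 1 satisfies the standard bound $E(R\wedge t)\le C\sqrt t$. Each hit is a coalescence with probability bounded below. By Wald's identity, the coalescence time truncated at $t$ has mean at most $C\sqrt t$. Markov's inequality gives (a).

(b) Count the sites at time $t-s$ whose lines reach the given site. For finite nonempty $A\subset\mathbb Z$ and $z\ne0$, we have $|A\setminus(A-z)|=|(A-z)\setminus A|\ge1$. So, as a function of $s$, this count is a time-changed simple symmetric walk from 1. It is absorbed at 0, and until then its jump rate is bounded below. This gives (b).

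(c) We use chaining, as in [NRS, BMSV]. We may assume $t=4^N$. For $0\le k\le N$, call $(y,u)$ a *level-$k$ point* if $u\in4^k\mathbb Z\cap(0,t]$ and $(y,u)$ is reached by a line from time $u-4^k$. Call it *bad* if the line from it deviates from slope $\bar v$ by more than $a2^{(N+k)/2}/30$ within time $8\cdot4^k$.

These two properties depend on disjoint time intervals. By (b), the expected number of bad level-$k$ points in the strip is at most
$$Ca\,8^{N-k}\exp\big(-ca2^{(N-k)/2}\big).$$
The sum over $k$ tends to 0 as $a\to\infty$, uniformly in $N$. By finite speed, the probability that some line in the strip deviates by $a2^N/8$ within two time units is at most $Ca8^Ne^{-ca2^N}$. This also tends to 0 uniformly.

Suppose neither kind of event occurs. A crossing line is within distance $r$ of the midline of the strip at some time $s$. Put $u_k=4^k(\lceil s/4^k\rceil+1)$. If $u_k\le t$, the line is at a level-$k$ point at time $u_k$. Moreover $u_0-s\le2$, $u_{k+1}-u_k\le8\cdot4^k$ and $u_N\ge t$. By induction on $k$, its distance from the midline up to time $t$ is at most
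$$r+\frac{a2^N}8+\sum_{k\le N}\frac{a2^{(N+k)/2}}{30}\le r+\frac{a2^N}4.$$
For large $a$, the line therefore cannot leave the strip. ∎

**End of the proof of Theorem 1.** For Model I, take $v=\bar v$.

- (A) follows from Lemma 13(b).
- (B) follows from Lemma 13(c), since discrepancies travel along lines.
- (C) follows from Lemma 13(a): all lines from an interval of $w$ sites have merged by time $t$, except with probability $Cw/\sqrt t$.
- (D) holds because $S=1$.

For Model II, take $v=-\bar v$.

- (A) follows from Lemma 13(a), since a wall requires two neighbouring lines to remain distinct.
- (B) follows from Lemma 13(c). If two wall configurations agree on a half-line, choose their spins to agree there too.
- (D) follows from [SS2, Theorem 1]. That theorem states that the interface of a swapping voter model is positive recurrent modulo translation, provided the rates have finite second moment, the voter rates are not all zero, and the symmetrised rates are irreducible.
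- For (C), Lemma 13(b) shows that two spin configurations differing at no more than $w$ sites coincide from time $Mw^2/2$ onwards, except with probability $C/\sqrt M$. In the even case, compare with a constant state. In the odd case, compare with a one-wall state. By positive recurrence, the latter process has exactly one wall at some time in $[Mw^2/2,Mw^2]$, with probability tending to 1 as $M\to\infty$, uniformly in $w\ge1$. ∎

**Proof of Corollary 3.** Part (a) is immediate from Theorem 1.

For (b), let $c_0$ be the voter flip rate, and let $c$ be the given rate, with $\|c-c_0\|_\infty\le\delta$. Let $\delta'$ be $\delta$ divided by the least positive value of $c_0$. Then
$$c=(1-\delta')c_0+c',\qquad 0\le c'\le C\delta.$$
By type symmetry, $c'$ is a function of the nearby walls, and it vanishes when there are none. Represent it by one move for each nonempty wall pattern. That move toggles the two walls next to the flipping site when the pattern is present, and otherwise does nothing. The resulting model is within $O(\delta)$ of Model II, so it is diffusive for small $\delta$.

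Theorem 2(b) gives extinction of finite sets of either type. Theorem 2(c) shows that invariant laws have no walls. Part (c) is a special case of (b). ∎
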